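\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\g{{\mathfrak g}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fl{{\mathfrak l}}
\def\fn{{\mathfrak n}}
\def\fs{{\mathfrak s}}
\def\U{{\cal U}}
\def\ad{{\rm ad}\,}
\def\Ad{{\rm Ad}\,}
\def\Re{{\rm Re}\,}
\def\osc{{\rm osc}\,}
\def\dist{{\rm dist}}
\def\la{\lambda}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\bs{\backslash}
\def\pf{\noindent{\bf Proof.} }
\def\qed{\par\hfill Q.E.D.\par\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{Stability of left-invariant vector fields\\ on compact homogeneous spaces}
\author{Claude}
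\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A conjecture of A.~Katok asserts that a left-invariant vector field $X$ on a compact quotient $\Gamma\bs G$ has closed range in $C^\infty$, unless its flow projects onto a Liouville flow on a torus. We prove the conjecture for all ergodic flows when $G$ is solvable, and we disprove it in general. There are mixing counterexamples on every compact irreducible quotient of ${\rm PSL}(2,\RR)^3$, and mixing unipotent ones in dimension five. For semisimple $G$ with finite center and no compact factors, we show that the range is closed under a Diophantine condition on the spectrum of $\ad X$, and for irreducible lattices in ${\rm PSL}(2,\RR)^d$ we obtain a necessary and sufficient condition. The positive results rest on a reduction to the case where $\ad X$ has purely imaginary spectrum, modelled on D.~M\"uller's reduction theorem for dissipative operators on the Heisenberg group.
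\end{abstract}

\section{Introduction}

Let $G$ be a connected Lie group with Lie algebra $\g$, let $\Gamma$ be a cocompact lattice in $G$, and put $M=\Gamma\bs G$. An element $X\in\g$ defines a vector field on $M$, whose flow $x\mapsto x\exp tX$ preserves the Haar measure. Consider the cohomological equation
\begin{equation}\label{1a}
Xf=g,\qquad f,g\in C^\infty(M).
\end{equation}
Following Katok \cite{Ka}, one calls $X$ {\it stable} if $XC^\infty(M)$ is closed in $C^\infty(M)$. By the Hahn--Banach theorem, this means that the $X$-invariant distributions are the only obstructions to solving \eqref{1a}.

We call $\theta\in\RR^l$ {\it Diophantine} if there are $c,\tau>0$ such that
\begin{equation}\label{1b}
|n\cdot\theta|\ge c\,|n|^{-\tau}\quad\text{for all } n\in\ZZ^l \text{ with } n\cdot\theta\ne0,
\end{equation}
and {\it Liouville} otherwise. This depends only on the $\QQ$-span of the entries of $\theta$. A constant vector field $\theta$ on a torus is stable exactly when it is Diophantine. The following conjecture of Katok is recorded among the open problems at the end of \cite{FFR}.

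\medskip\noindent{\bf Conjecture.} {\it A homogeneous flow on a compact homogeneous space which is not stable projects onto a Liouville linear flow on a torus.}
\medskip

One should think of ergodic flows here, since a Liouville one-parameter subgroup of ${\rm SU}(3)$ would otherwise be a trivial exception. Our purpose is to decide this conjecture, and to find large classes of flows for which it holds.

The evidence for it is of two kinds. In the presence of hyperbolicity, the smooth cohomological equation has been solved for Anosov flows \cite{LMM}, for ergodic automorphisms of tori \cite{Ve} (see \cite{GS} for nilmanifolds), and for accessible partially hyperbolic systems under bunching conditions \cite{KK}, \cite{Wi}; see also \cite{Wa2} for semisimple groups. In the absence of hyperbolicity, Flaminio and Forni proved stability for horocycle flows \cite{FF1} and for Diophantine nilflows \cite{FF2}. Twisted horocycle flows are treated in \cite{FFT}, and classes of unipotent flows in higher rank in \cite{Wa1}. To our knowledge, the conjecture has remained open for solvable as well as for semisimple groups.

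Our approach comes from M\"uller's work \cite{Mu} on local solvability of dissipative second order operators $L$ on the Heisenberg group. He splits the Hamilton map of $L$ into the Jordan blocks with real and with non-real eigenvalues. The latter make the semigroup $e^{tL}$ decay exponentially. Integration by parts in $t$ then gives an identity $LK=R\delta_0$, with a differential operator $R$ in place of the identity, and this reduces the problem to Hamilton maps with real spectrum. For us, $i\,\ad X$ takes the place of the Hamilton map. Integration in time gives identities $KX=P$ with $K$ bounded between Sobolev spaces, and the operators $P$ which occur generate an ideal of the enveloping algebra. Under an arithmetic condition, which is often automatic, this ideal can be inverted on a complement of the functions that it annihilates. What remains is a quotient flow with purely imaginary spectrum (Theorem \ref{2A}).

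For solvable groups the remaining flow is a nilflow, and the conjecture follows (Theorem \ref{2C}). For semisimple groups it is the product of a unipotent flow and a rotation. We show that the small divisors of the rotation can destroy stability even though the flow is mixing (Theorem \ref{2E}). So the conjecture is false.

\medskip
The results are stated in Section \ref{results}. Section \ref{algebra} provides the algebraic preparations, and Section \ref{examples} the counterexamples. In Section \ref{poincare} we prove a Poincar\'e inequality along the orbits of a normal subgroup. The reduction is carried out in Section \ref{reduction}, and Section \ref{imaginary} deals with the imaginary spectrum in semisimple groups.

\section{Statement of the main results}\label{results}

Let $\U$ be the complex enveloping algebra of $\g$, acting on $C^\infty(M)$, and let $P^*$ be the formal adjoint of $P\in\U$. We write $\|\cdot\|$ for the norm of $L^2(M)$, and $\|f\|_s^2=\sum_j\|P_jf\|^2$, where the $P_j$ form a basis of the elements of order $\le s$. The same notation is used in other unitary representations. By the open mapping theorem, $X$ is stable if and only if for every $s$ there are $s'$ and $C$ such that
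\begin{equation}\label{2a}
\inf\{\|f-h\|_s:\ h\in C^\infty(M),\ Xh=0\}\le C\|Xf\|_{s'},\qquad f\in C^\infty(M).
\end{equation}
All estimates involving $s$ and $s'$ are to be read with these quantifiers.

For $\mu\in\RR$, let $\g_\mu\subset\g$ be the subspace whose complexification is the sum of the generalized eigenspaces of $\ad X$ for the eigenvalues of real part $\mu$. Then
\begin{equation}\label{2b}
\g=\bigoplus_\mu\g_\mu,\qquad[\g_\mu,\g_\nu]\subset\g_{\mu+\nu}.
\end{equation}
The subalgebra $\fa=\fa_X$ generated by the $\g_\mu$ with $\mu\ne0$ is normalized by $\g_0$, and is therefore an ideal. On $\g/\fa$, the spectrum of $\ad X$ is purely imaginary.

Let $\fb$ be any ideal of $\g$, and $B$ the corresponding connected subgroup. We put
\[
F:=\overline{\Gamma B},\qquad M_\fb:=F\bs G .
\]
The space $M_\fb$ is a quotient of $M$ on which $B$ acts trivially. Let $L$ be the universal covering group of the identity component $F^0$, $\fl$ its Lie algebra, and $\Lambda\subset L$ the preimage of $\Gamma\cap F^0$. Since $F^0$ is open in $F$, we have $F=\Gamma F^0$. Hence $\Lambda\bs L=\Gamma\bs F$ is compact, and the $B$-orbit of the base point is dense in it. Consider the canonical homomorphism
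\[
\chi:L\to\fl/([\fl,\fl]+\fb)\cong\RR^m .
\]
The group $\chi(\Lambda)$ is finitely generated and dense in $\RR^m$. Choose generators $y_1,\dots,y_p$ and linear coordinates in which $y_1,\dots,y_m$ is the standard basis. We say that $\fb$ has {\it property} (D) if, for some such choice, there are $c,\tau>0$ with
\begin{equation}\tag{D}
\max_j\,\dist(q\cdot y_j,\ZZ)\ge c\,|q|^{-\tau}\quad\text{for all } q\in\ZZ^m\setminus\{0\}.
\end{equation}
For $m=0$ this is no condition.

The reduction theorem reads as follows.

\begin{theorem}\label{2A}
Assume that $\fa=\fa_X$ has property {\rm (D)}. Then $X$ is stable on $M$ if and only if it is stable on $M_\fa$. In particular, $X$ is stable if $M_\fa$ is a point.
\end{theorem}

\begin{proposition}\label{2B}
If $G$ is semisimple without compact factors, then every ideal has property {\rm (D)}. If $G$ is solvable, then $\fa_X$ has property {\rm (D)} for every $X\in\g$.
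\end{proposition}

Together with \cite{FF2}, this proves Katok's conjecture for solvable groups.

\begin{theorem}\label{2C}
Assume that $G$ is solvable and that the flow of $X$ is ergodic. Then $X$ is stable if and only if no Liouville linear flow on a torus is a smooth factor of this flow.
\end{theorem}

We turn to semisimple groups without compact factors. Here $\Gamma$ is {\it irreducible} if $\Gamma B$ is dense for every connected normal subgroup $B\ne\{e\}$. Let $\theta(X)$ be the vector formed by the imaginary parts of the eigenvalues of $\ad X$.

\begin{theorem}\label{2D}
Let $G$ be semisimple, with finite center and without compact factors. Then $X$ is stable in each of the following cases:
\begin{enumerate}
\item[(i)] $\Gamma$ is irreducible, and the spectrum of $\ad X$ is not purely imaginary;
\item[(ii)] $\theta(X)$ is Diophantine.
\end{enumerate}
In particular, every unipotent flow on $M$ is stable.
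\end{theorem}

The Diophantine condition cannot be omitted. Let $S:={\rm PSL}(2,\RR)$, and let $H,U,V$ be the usual basis of its Lie algebra, so that
\begin{equation}\label{2c}
[H,U]=2U,\qquad[H,V]=-2V,\qquad[U,V]=H.
\end{equation}
The element $\Theta:=(U-V)/2$ generates the rotation subgroup.

\begin{theorem}\label{2E}
Let $\Gamma$ be an irreducible cocompact lattice in $S^d$. Then $X$ fails to be stable if and only if the spectrum of $\ad X$ is purely imaginary and $\theta(X)$ is Liouville.
\end{theorem}

Such lattices exist for every $d$; they arise from quaternion division algebras over totally real fields. Take $d=3$, a Liouville number $\vartheta$, and
\[
X=(U,\Theta,\vartheta\Theta).
\]
The flow of $X$ is mixing by the Howe--Moore theorem \cite{HM}. It therefore has no non-trivial linear toral flow as a factor, not even measurably. Since $X$ is not stable, {\it Katok's conjecture is false}.

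\medskip
Two further counterexamples live on flat torus bundles. Let $\Gamma_0\subset S$ be a torsion-free cocompact lattice, and let $\rho:\Gamma_0\to\RR^l$ be a homomorphism whose image is dense modulo $\ZZ^l$. Put
\begin{equation}\label{2d}
G=S\times\RR^l,\qquad\Gamma=\{(\gamma,\rho(\gamma)+n):\gamma\in\Gamma_0,\ n\in\ZZ^l\}.
\end{equation}

\begin{example}\label{2F}{\rm
Let $l=1$ and $\rho=\vartheta\rho_0$, where $\rho_0:\Gamma_0\to\ZZ$ is surjective and $\vartheta$ is irrational. For $X=H$ the flow is mixing and $M_\fa$ is a point. We shall see that $X$ is stable if and only if $(1,\vartheta)$ is Diophantine. Thus Theorem \ref{2A} fails without (D).}
\end{example}

\begin{example}\label{2G}{\rm
Let $l=2$ and $X=U+\theta$, where $\theta\in\RR^2$ is Liouville. The flow is unipotent and mixing, and we shall see that it is not stable, for any $\rho$ as above.}
\end{example}

\begin{remarks}{\rm
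(a) For simple $G$, the flows in Theorem \ref{2D}(i) are accessible, and that case should be regarded as known (compare \cite{Wi}, \cite{Wa2}). Theorem \ref{2A} requires neither accessibility nor ergodicity.

(b) A condition like \eqref{1b} also appears in \cite[Theorem 2.5]{Mu}. There it is needed only when the nilpotent part vanishes. In Theorem \ref{2E} it is needed regardless of the nilpotent part.

(c) We do not classify all stable homogeneous flows. For instance, the case of purely imaginary spectrum and Liouville $\theta(X)$ is left open for general simple groups.}
\end{remarks}

\section{On the algebraic structure of $\ad X$}\label{algebra}

For $P\in\U$ and $Z\in\g$ we write $P\prec Z$ if there are $C$ and $s$ such that
\[
\|Pf\|\le C\|Zf\|_s\quad\text{for all } f\in C^\infty(M).
\]
If $\fb$ is an ideal, $\nabla_\fb f$ denotes the tuple of derivatives of $f$ along a basis of $\fb$. The grading \eqref{2b} extends to a grading $\U=\bigoplus_\mu\U^\mu$. Since the $\g_\mu$ are real, each $\U^\mu$ is invariant under $P\mapsto P^*$.

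\begin{lemma}\label{3A}
Let $Z\in\g$, and assume that $P\prec Z$ whenever $P\in\U^\mu$ with $\mu\ne0$. Then $P\prec Z$ for all $P\in\U\fa$. Consequently, $\|\nabla_\fa f\|_s\le C\|Zf\|_{s'}$.
\end{lemma}

\pf A left ideal of $\U$ meets $\g$ in a subalgebra. Hence $\U\fa$ is spanned by the products $QY$ with $Q\in\U^\nu$, $Y\in\g_\mu$ and $\mu\ne0$. Only the case $\nu=-\mu$ needs an argument. In that case
\[
\|QYf\|^2\le\|Q^*QYf\|\,\|Yf\|,
\]
and the hypothesis applies to both $Q^*QY\in\U^{-\mu}$ and $Y\in\U^\mu$.
\qed

For the classical theorems on lattices used in the rest of this section we refer to \cite[Chapters II, III and V]{Ra}.

\medskip
\noindent{\bf Proof of Proposition \ref{2B}.} The subalgebra $\fl$ is normalized by $\Gamma$. If $G$ is semisimple without compact factors, Borel's density theorem shows that $\fl$ is an ideal. Then $[\fl,\fl]=\fl$ and $m=0$.

Let now $G$ be solvable and $\fb=\fa$. We may take $G$ simply connected. Let $N$ be its nilradical, so that $\fa\subset[\g,\g]\subset\fn$. By Mostow's theorem, $\Gamma\cap N$ is a lattice in $N$, and $\Gamma N/N$ is a lattice in the vector group $G/N$. By Malcev's theory, the $\ZZ$-span of $\log(\Gamma\cap N)$ is a lattice in $\fn$. It is invariant under $\Ad\Gamma$ and defines a rational structure on $\fn$. A connected subgroup of $N$ meets $\Gamma$ in a cocompact subgroup if and only if its Lie algebra is rational.

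By Lie's theorem, $\Ad G$ is triangular on $\fn^\CC$. The moduli of the diagonal entries are $e^{r_j(g)}$, with linear forms $r_j$ on $G/N$. The real parts of the eigenvalues of $\ad X$ on $\fn$ are the numbers $r_j(X):=r_j(\exp X)$. Choose $\gamma\in\Gamma$ at which distinct forms $r_j$ take distinct values. Let $\Sigma$ be the set of eigenvalues of $\Ad\gamma$ on $\fn^\CC$ whose modulus is $e^{r_j(\gamma)}$ for some $j$ with $r_j(X)\ne0$. Let $E_\Sigma$ be the sum of the corresponding generalized eigenspaces.

Only forms with $r_j(X)=0$ occur in $\fn/\fa$, so $E_\Sigma\subset\fa^\CC$. Only forms with $r_j(X)\ne0$ occur in $\fa/[\fa,\fa]$, so $E_\Sigma$ maps onto the complexification of this quotient. As $\fa$ is nilpotent,
\begin{equation}\label{3a}
E_\Sigma\ \text{ generates the Lie algebra }\ \fa^\CC .
\end{equation}
In particular, $\fa$ is defined over the field of real algebraic numbers.

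The sum of the Galois conjugates of $\fa^\CC$ is the complexification of a rational, $\Gamma$-invariant ideal $\fl_1$ of $\fn$. The group $\Gamma\exp\fl_1$ is closed, so $\fl\subset\fl_1$. On the other hand, $\fl$ is rational and contains $\fa$. Thus
\begin{equation}\label{3b}
\fl=\fl_1 .
\end{equation}
It follows that $[\fl,\fl]+\fa$ is defined over the real algebraic numbers, and that the $y_j$ have algebraic coordinates.

Let $q\in\ZZ^m\setminus\{0\}$. Since $\chi(\Lambda)$ is dense, some $q\cdot y_j$ is not an integer. Its difference from the nearest integer is a non-zero element of a fixed number field, with bounded denominator and with conjugates of size $O(|q|)$. Taking its norm, we obtain (D).
\qed

\begin{lemma}\label{3B}
Let $G$ be solvable and simply connected, let $\fb=\fa$, and assume that the flow of $X$ is ergodic. Then $F^0$ is normal in $G$, and all eigenvalues in the adjoint representation of $G/F^0$ have modulus one.
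\end{lemma}

\pf We keep the notation of the last proof. Let $\Sigma'$ be the set of Galois conjugates of elements of $\Sigma$. By \eqref{3a} and \eqref{3b}, $\fl^\CC$ is the ideal of $\fn^\CC$ generated by $E_{\Sigma'}$.

The group $N$ acts trivially on the successive quotients of the lower central series of $\fn/\fl$. Therefore all elements of $N\gamma$ have the same eigenvalues on $\fn/\fl$, and none of these lies in $\Sigma'$. For $g\in G$ we have $g\gamma g^{-1}\in N\gamma$, and $\Ad(g)E_{\Sigma'}$ is the sum of the generalized eigenspaces of this element for the eigenvalues in $\Sigma'$. Hence $\Ad(g)E_{\Sigma'}\subset\fl^\CC$, and $F^0$ is normal.

Let $r$ be the vector of those forms $r_j$ which occur in $\fn/\fl$. Then $r(X)=0$, because $\fa\subset\fl$. The group $r(\Gamma)$ is discrete, since a bound on $r(\gamma')$ leaves only finitely many possibilities for the integral characteristic polynomial of $\Ad\gamma'$ on $\fn/\fl$. So $r$ induces a continuous, flow-invariant map of $M$ onto the torus $r(G)/r(\Gamma)$. Ergodicity forces $r=0$. Finally, $G$ acts trivially on $\g/\fn$.
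\qed

\section{Examples}\label{examples}

{\bf Example \ref{2F}.} In the setting \eqref{2d} the set $\Gamma S$ is dense in $G$, so that the only $S$-invariant functions in $L^2(M)$ are the constants. By \cite{HM}, the flows of $H$ and $U$ are mixing.

For $X=H$ and $l=1$, the ideal $\fa$ is the Lie algebra of $S$, the space $M_\fa$ is a point, and $\chi(\Lambda)=\ZZ+\vartheta\ZZ$. If $(1,\vartheta)$ is Diophantine, Theorem \ref{2A} gives stability.

For the converse, use a partition of unity to find a real $\psi\in C^\infty(S)$ with $\psi(\gamma x)=\psi(x)+\rho_0(\gamma)$. For integers $p$ and $q\ne0$ with $|q\vartheta-p|\le1$, the function
\[
f(x,u)=\exp\big(2\pi i\,[qu-(q\vartheta-p)\psi(x)]\big)
\]
is $\Gamma$-invariant, of modulus one and of mean zero. It satisfies $\|Hf\|_s\le C_s|q|^s|q\vartheta-p|$. So \eqref{2a} fails if $(1,\vartheta)$ is Liouville. This mechanism is familiar from slowly mixing compact group extensions, see \cite{Do}.

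\bigskip
The other counterexamples depend on a sign condition: the spectrum of $-iU$ may be a half-line. For even $k\ge2$, let $D_k$ be the discrete series representation of $S$ of lowest weight $k$. It is realized on the radial functions in $L^2(\RR^{2k})$, as a part of the oscillator representation, by
\[
U=\tfrac i2|y|^2,\qquad V=\tfrac i2\Delta_y,\qquad H=y\cdot\nabla_y+k
\]
(see \cite{HT}). The Gaussian $e^{-|y|^2/2}$ is a lowest weight vector.

\begin{lemma}\label{4A}
Let $p\ge1$, and consider the representation $D_k^{\otimes p}$ of $S^p$. There are a smooth vector $v$ and constants $s_0$ and $c>0$ such that for every $\la>0$ the equation
\[
(U_1+\dots+U_p+i\la)v_\la=v
\]
has a smooth solution with $\|v_\la\|_{s_0}\ge c/\la$.
\end{lemma}

\pf The representation acts on the functions of $y\in(\RR^{2k})^p$ which are radial in each of the $p$ variables. The Schwartz functions among them are smooth vectors. Since $\sum_j\Theta_j$ is a multiple of the Hermite operator, there is an $s_0$ such that $|h(0)|\le C\|h\|_{s_0}$ for all these functions $h$. Put
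\[
v(y)=e^{-|y|^2/2},\qquad v_\la(y)=\frac{-i\,v(y)}{\la+|y|^2/2}.
\]
Both are Schwartz functions, and $|v_\la(0)|=1/\la$.
\qed

\noindent{\bf Example \ref{2G}.} Write $L^2(M)=\bigoplus_{n\in\ZZ^2}{\cal H}_n$, where $u\in\RR^2$ acts on ${\cal H}_n$ by $e^{2\pi in\cdot u}$. On ${\cal H}_n$ we have $X=U+2\pi i\,n\cdot\theta$. Since the flow of $U$ is mixing, so is that of $X$.

The lowest weight vectors of weight $4$ in ${\cal H}_n$ correspond to the holomorphic quadratic differentials, with values in a flat unitary line bundle, on the compact Riemann surface defined by $\Gamma_0$. By the Riemann--Roch theorem they form a space of dimension $3({\rm genus}-1)>0$. So every ${\cal H}_n$ contains a copy of $D_4$.

If $n\cdot\theta>0$, Lemma \ref{4A} gives smooth functions $f_n,g_n\in{\cal H}_n$ with
\begin{equation}\label{4a}
Xf_n=g_n,\qquad\|g_n\|_s\le C_s|n|^s,\qquad\|f_n\|_{s_0}\ge\frac c{n\cdot\theta},
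\end{equation}
where the constants do not depend on $n$. The kernel of $X$ consists of the constants, and $f_n$ lies in a $G$-invariant subspace orthogonal to them. Thus \eqref{2a} would imply $n\cdot\theta\ge c'|n|^{-s'}$ whenever $n\cdot\theta>0$. This is false for Liouville $\theta$, so $X$ is not stable.

\bigskip
The next proposition is one half of Theorem \ref{2E}.

\begin{proposition}\label{4B}
Let $\Gamma\subset S^d$ be an irreducible cocompact lattice. If $\ad X$ has purely imaginary spectrum and $\theta(X)$ is Liouville, then $X$ is not stable.
\end{proposition}

\pf After applying an automorphism to each factor, we may assume that $X_j=U$ for $j$ in a set $I$, and that $X_j=\theta_j\Theta$ for $j$ in the complementary set $J$. The vector $\theta=(\theta_j)_{j\in J}$ is Liouville. Let $K\subset S$ be the rotation subgroup.

The space $L^2(M)$ is a direct sum of irreducible representations $\pi_1\otimes\dots\otimes\pi_d$. By the irreducibility of $\Gamma$, no $\pi_j$ is trivial unless the summand consists of the constants. We claim that there is a non-constant summand such that
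\begin{equation}\label{4b}
\pi_j=D_k\ \text{ for } j\in I,\qquad\pi_j\text{ has a non-zero $K$-fixed vector for } j\in J,
\end{equation}
with some even $k$. This is clear if $I=\emptyset$.

Otherwise, we use a Poincar\'e series. Let $c_k(x)=\langle D_k(x)w,w\rangle$, where $w$ is a unit lowest weight vector. Then $|c_k(x)|=\cosh(r/2)^{-k}$, where $r$ is the hyperbolic distance from $xK$ to $K$, and $c_k$ is integrable for $k\ge4$. Choose a right $K$-invariant $\psi\in C_0^\infty(S)$ with $\psi(e)=1$. For $z\in S^d$ put
\[
\vp(x)=\prod_{j\in I}c_k(x_j)\prod_{j\in J}\psi(x_j),\qquad
\Phi(x)=\sum_{\gamma\in\Gamma}\vp(z^{-1}\gamma x).
\]
Bounded right translations change $|c_k|$ by bounded factors. Comparison with an integral therefore shows that the series converges absolutely and locally uniformly for $k\ge4$.

Fix $j\in I$. The projection of $\Gamma$ to the $j$-th factor is injective. Indeed, its kernel is a discrete subgroup of $S^{d-1}$ normalized by a dense subgroup, hence central, hence trivial. As $\Gamma$ is countable, we can choose $z$ so that $z_j^{-1}\gamma_jz_j\notin K$ for all $\gamma\ne e$. Then $\Phi(z)\to1$ as $k\to\infty$, by dominated convergence. For large $k$, therefore, $\Phi\ne0$. It is a lowest weight vector of weight $k$ for the factors in $I$, and it is $K$-invariant for those in $J$. Any summand in which $\Phi$ has a non-zero component satisfies \eqref{4b}.

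For $j\in J$, $\pi_j$ belongs to the spherical principal series or to the complementary series. For every $n_j\in\ZZ$ it thus contains a unit vector $e_{n_j}$ with $\Theta e_{n_j}=in_je_{n_j}$ and $\|e_{n_j}\|_s\le C_s(1+|n_j|)^s$. For $n\in\ZZ^J$, let $e_n$ be the tensor product of these vectors, and assume that $\la=n\cdot\theta>0$. Put
\[
g_n=v\otimes e_n,\qquad f_n=v_\la\otimes e_n ,
\]
with $v$ and $v_\la$ from Lemma \ref{4A}. If $I=\emptyset$, take instead the scalars $v=1$ and $v_\la=-i/\la$, and $s_0=0$. In both cases \eqref{4a} holds.

If $I\ne\emptyset$, the flow is mixing by \cite{HM}, and we conclude as in Example \ref{2G}. If $I=\emptyset$, then $f_n$ is an eigenfunction with non-zero eigenvalue. It is orthogonal to the kernel of $X$, and \eqref{2a} fails for $s=0$.
\qed

\section{A Poincar\'e inequality along normal subgroups}\label{poincare}

Let $\fb$ be an ideal, and recall $F,L,\Lambda,\chi$ from Section \ref{results}. Averaging with respect to the invariant probability measure on $\Gamma\bs F$,
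\[
\Pi_\fb f(\Gamma g):=\int_{\Gamma\bs F}f(xg)\,dx,
\]
defines a continuous projection of $C^\infty(M)$ onto $C^\infty(M_\fb)$. It commutes with right translations, and hence with $\U$.

\begin{theorem}\label{5A}
If $\fb$ has property {\rm (D)}, then
\[
\|f-\Pi_\fb f\|_s\le C\|\nabla_\fb f\|_{s'},\qquad f\in C^\infty(M).
\]
\end{theorem}

We first show that the $B$-orbit of the base point fills $\Lambda\bs L$ at a polynomial rate. Until the proof of the theorem, $B$ denotes the connected subgroup of $L$ with Lie algebra $\fb$, so that $\Lambda B$ is a dense subgroup of $L$. Fix a left-invariant Riemannian metric on $L$, with distance $d$.

For $h\in\Lambda B$, define the {\it cost} $c(h)$ as the infimum of the lengths of the paths in $\Lambda\bs L$ which are tangent to $\fb$ and join $\Lambda$ to $\Lambda h$. Right translation by $h$ maps paths tangent to $\fb$ to paths tangent to $\fb$, and multiplies lengths by at most $\|\Ad h^{-1}\|$. Hence
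\begin{equation}\label{5a}
c(h'h)\le c(h)+C\,c(h'),\qquad c(h^{-1})\le C\,c(h),
\end{equation}
with $C$ uniform for $h$ in a compact set.

\begin{lemma}\label{5B}
Assume {\rm (D)}, and let $\Omega\subset L$ be compact. There are $C$ and $\kappa$ such that for all $h\in\Omega$ and $0<\ve<1$ one can find $h'\in\Lambda B$ with $d(h,h')\le\ve$ and $c(h')\le C\ve^{-\kappa}$.
\end{lemma}

\pf {\it Step 1.} Put $\kappa_0=m+\tau$. We claim that for $y$ in a bounded subset of $\RR^m$ there is an $n\in\ZZ^p$ with
\begin{equation}\label{5b}
|n|\le C\ve^{-\kappa_0},\qquad\Big|\sum_jn_jy_j-y\Big|\le\ve .
\end{equation}
Let $\psi\ge0$ be a bump function on $\RR^m/\ZZ^m$ with integral one, supported within distance $\ve$ of $y$, and such that $\sum_q|q|^\tau|\hat\psi(q)|\le C\ve^{-\kappa_0}$. Sum the geometric series and use (D). This shows that the mean of $\psi(\sum n_jy_j)$ over $0\le n_j<R$ equals $1+O(R^{-1}\ve^{-\kappa_0})$. The mean is positive if $R$ is a large multiple of $\ve^{-\kappa_0}$. Changing $n_1,\dots,n_m$ by $O(R)$, we get \eqref{5b}.

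\smallskip
{\it Step 2.} The kernel $L'$ of $\chi$ is closed and connected, and it is generated by $B$ and the commutators. So $D':=\Lambda B\cap L'$ is dense in $L'$. Let $\Omega'=\{h\in L':d(e,h)\le1\}$, and put
\[
\ell(\ve):=1+\sup_{h\in\Omega'}\ \inf\{c(h'):h'\in D',\ d(h,h')<\ve\}.
\]
This is finite, by compactness. We claim:

\smallskip
\noindent$(*)$ {\it Every $h$ in a given compact subset of $L$ lies within distance $C\ve$ of an element of $\Lambda B$ of cost at most $C(\ell(\ve)+\ve^{-\kappa_0})$.}
\smallskip

Fix a smooth section $\sigma$ of $\chi$ with $\sigma(0)=e$, and elements $\delta_j\in\Lambda$ with $\chi(\delta_j)=y_j$. Apply \eqref{5b} to $y=\chi(h)$. Join $0$ to $n$ by a lattice path in $\ZZ^p$ which has $J\le C\ve^{-\kappa_0}$ unit steps and stays at bounded distance from the segment $[0,n]$. Its image $0=z_0,z_1,\dots,z_J$ in $\RR^m$ stays in a fixed ball, its steps are of the form $\pm y_j$, and $|z_J-y|\le\ve$.

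Starting from $h_0=e$, we construct $h_i\in\Lambda B$ with $\chi(h_i)=z_i$ and $d(h_i,\sigma(z_i))\le1$. If $z_{i+1}=z_i\pm y_j$, then $\sigma(z_{i+1})(\delta_j^{\pm1}h_i)^{-1}$ lies in a fixed compact subset of $L'$. We approximate it sufficiently well by an element $u$ from a fixed finite subset of $D'$, and put $h_{i+1}=u\delta_j^{\pm1}h_i$. By \eqref{5a}, $c(h_{i+1})\le c(h_i)+C$. Thus $c(h_J)\le C\ve^{-\kappa_0}$.

The point $h_*=h\sigma(y)^{-1}\sigma(z_J)$ is within $C\ve$ of $h$, and $h_*h_J^{-1}$ lies in a fixed compact subset of $L'$. Therefore $h_*=ubh_J$, with $b\in\Omega'$ and with $u$ from a fixed finite subset of $D'$. Replacing $b$ by an $\ve$-approximation of cost at most $\ell(\ve)$, we obtain $(*)$.

\smallskip
{\it Step 3.} It remains to bound $\ell$. We use the commutator argument of the Solovay--Kitaev theorem (see \cite{DN}, and also \cite{Do}). Let $\ve$ be small and $h\in\Omega'$. Choose $h'\in D'$ with $d(h,h')<\ve$ and $c(h')\le\ell(\ve)$. Then $h=h'\exp Z$, with $Z\in[\fl,\fl]+\fb$ and $|Z|\le C\ve$. We can write
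\[
Z=Z_0+\sum_i[P_i,Q_i],\qquad Z_0\in\fb,\quad|Z_0|\le C\ve,\quad|P_i|+|Q_i|\le C\ve^{1/2},
\]
with a fixed number of terms. By $(*)$, there are $p_i,q_i\in\Lambda B$ within $C\ve$ of $\exp P_i$ and $\exp Q_i$, of cost at most $C(\ell(\ve)+\ve^{-\kappa_0})$. The Baker--Campbell--Hausdorff formula gives
\[
p_iq_ip_i^{-1}q_i^{-1}=\exp\big([P_i,Q_i]+O(\ve^{3/2})\big).
\]
Hence $h'\exp(Z_0)\prod_ip_iq_ip_i^{-1}q_i^{-1}$, which belongs to $D'$, is within $C\ve^{3/2}<\ve/2$ of $h$. By \eqref{5a},
\[
\ell(\ve/2)\le C\big(\ell(\ve)+\ve^{-\kappa_0}\big)
\]
for all small $\ve$. Iteration shows that $\ell(\ve)$ is bounded by a constant times a power of $1/\ve$. The lemma now follows from $(*)$.
\qed

\noindent{\bf Proof of Theorem \ref{5A}.} For $\vp\in C^\infty(\Lambda\bs L)$, let $\osc\vp=\sup|\vp(x)-\vp(x')|$. Lemma \ref{5B} implies
\begin{equation}\label{5c}
\osc\vp\le C\ve^{-\kappa}\|\nabla_\fb\vp\|_\infty+C\ve\|\nabla\vp\|_\infty,\qquad0<\ve<1 .
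\end{equation}
We remove the last term by a dyadic decomposition. Fix an integer $r>2\kappa$. Choose $\zeta\in C_0^\infty(\fl)$, supported near $0$, with integral one and with vanishing moments of orders $1,\dots,r-1$. For $0<\delta\le1$ put
\[
S_\delta\vp(x)=\int_\fl\vp(x\exp\delta Z)\,\zeta(Z)\,dZ .
\]
Subtracting a constant from $\vp$ and differentiating the convolution kernel, we find $\|\nabla S_\delta\vp\|_\infty\le C\delta^{-1}\osc\vp$. For $Y\in\fb$ we have
\[
YS_\delta\vp(x)=\int_\fl\big((e^{-\delta\,\ad Z}Y)\vp\big)(x\exp\delta Z)\,\zeta(Z)\,dZ ,
\]
and $e^{-\delta\,\ad Z}Y\in\fb$. Taylor's formula in the variable $\delta Z$ therefore gives
\[
\|\nabla_\fb(S_\delta\vp-\vp)\|_\infty\le C\delta^r\|\nabla_\fb\vp\|_{C^r}.
\]

Write $\vp=\sum_{j\ge0}\vp_j$, with $\vp_0=S_1\vp$ and $\vp_j=S_{2^{-j}}\vp-S_{2^{1-j}}\vp$. Apply \eqref{5c} to $\vp_j$ with $\ve=\eta4^{-j}$, and sum over $j$. The result is
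\[
\osc\vp\le C\eta^{-\kappa}\sum_j2^{(2\kappa-r)j}\,\|\nabla_\fb\vp\|_{C^r}+C\eta\sum_j2^{-j}\,\osc\vp .
\]
For small $\eta$ this yields $\osc\vp\le C\|\nabla_\fb\vp\|_{C^r}$.

Now take $\vp(x)=f(xg)$, with $g$ in a compact subset of $G$ which maps onto $M$. Since $\fb$ is an ideal of $\g$, we get
\[
\|f-\Pi_\fb f\|_\infty\le C\|\nabla_\fb f\|_{C^r(M)}.
\]
Finally, apply this to $Pf$ with $P\in\U$. As $\Pi_\fb P=P\Pi_\fb$ and $\fb\,\U\subset\U\fb$, the theorem follows from the Sobolev embedding theorem.
\qed

\section{Reduction to purely imaginary spectrum}\label{reduction}

\begin{proposition}\label{6A}
For every $X\in\g$ we have
\[
\|\nabla_\fa f\|_s\le C\|Xf\|_{s'},\qquad f\in C^\infty(M).
\]
\end{proposition}

\pf Let $e^{tX}$ be the unitary group on $L^2(M)$ induced by the flow, and let $P\in\U^\mu$ with $\mu>0$. Then
\[
Pe^{tX}=e^{tX}P_t,\qquad\text{where } P_t=e^{-t\,\ad X}P .
\]
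If $P$ has order $k$, then $P_t$ stays in the finite-dimensional space of elements of $\U^\mu$ of order at most $k$. On this space all eigenvalues of $\ad X$ have real part $\mu$, so $P_t=O(e^{-\mu t/2})$ as $t\to+\infty$. We integrate $\frac d{dt}Pe^{tX}f=e^{tX}P_tXf$ over $t>0$. The boundary term at infinity vanishes, and
\begin{equation}\label{6a}
Pf=-\int_0^\infty e^{tX}P_t\,Xf\,dt .
\end{equation}
Thus $\|Pf\|\le C\|Xf\|_k$. For $\mu<0$ we integrate over $t<0$ instead. Lemma \ref{3A} completes the proof.
\qed

When $P$ is a product of stable vector fields, or of unstable ones, \eqref{6a} is the classical formula of Liv\v sic theory, see \cite{LMM}. Using it on all of $\U^\mu$ is what gives control of derivatives in the neutral directions.

\bigskip
\noindent{\bf Proof of Theorem \ref{2A}.} The topological direct sum
\[
C^\infty(M)=\ker\Pi_\fa\oplus C^\infty(M_\fa)
\]
is preserved by $X$. On $\ker\Pi_\fa$, Theorem \ref{5A} and Proposition \ref{6A} give $\|f\|_s\le C\|Xf\|_{s'}$, so $X$ has closed range there. Hence $X$ has closed range in $C^\infty(M)$ if and only if it has closed range in $C^\infty(M_\fa)$.
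\qed

\noindent{\bf Proof of Theorem \ref{2C}.} Suppose that $\Psi:M\to\RR^l/\ZZ^l$ is smooth, with $\Psi(x\exp tX)=\Psi(x)+t\theta$. If $n\cdot\theta\ne0$, then $f=e^{2\pi in\cdot\Psi}$ has modulus one and mean zero, and $\|Xf\|_s\le C_s|n|^s|n\cdot\theta|$. So \eqref{2a} fails if $\theta$ is Liouville.

For the converse we use two known results.
\begin{enumerate}
\item[(a)] An ergodic homogeneous flow on a compact quotient of a connected solvable Lie group of class (I), that is, one whose adjoint representation has only eigenvalues of modulus one, is smoothly conjugate to a nilflow (Auslander and Green \cite{AG}; see also \cite{FFR}).
\item[(b)] An ergodic nilflow on a compact nilmanifold is stable if the linear flow which it induces on the abelianized torus is Diophantine (Flaminio and Forni \cite{FF2}).
\end{enumerate}
We may take $G$ simply connected. By Lemma \ref{3B} and (a), the flow on $M_\fa$ is smoothly conjugate to a nilflow. The associated linear flow is a smooth factor of the flow on $M$, so it is Diophantine by hypothesis. By (b), $X$ is stable on $M_\fa$. By Proposition \ref{2B} and Theorem \ref{2A}, it is stable on $M$.
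\qed

\section{The imaginary spectrum in semisimple groups}\label{imaginary}

Throughout this section, $H,U,V$ are any elements of $\g$ which satisfy \eqref{2c}, and $\fs$ is their span. Then $\ad U$ is locally nilpotent on $\U$. We need a priori estimates for $U+i\la$ with $\la\in\RR$. For ${\rm PSL}(2,\RR)$ itself, sharper estimates were obtained in \cite{FF1} and \cite{FFT} from models of the irreducible representations. The proofs below use only commutation relations, and they need no spectral gap.

\begin{lemma}\label{7A}
For every $s$ there are $s',r,C$ such that for all real $\la\ne0$
\[
\|f\|_s\le C(1+|\la|^{-1})^r\,\|(U+i\la)f\|_{s'},\qquad f\in C^\infty(M).
\]
\end{lemma}

\pf Put $g=(U+i\la)f$ and $[f]_k=\sum_{j\le k}\|H^jf\|$. We first show that
\begin{equation}\label{7a}
|\la|\,[f]_k\le C_k\,[g]_{2k+1}.
\end{equation}
We have $[H^{2k+1},U+i\la]=q(H)U$, with $q(z)=z^{2k+1}-(z-2)^{2k+1}$. Apply this to $f$ and pair with $f$. Since $H$ and $U+i\la$ are skew-symmetric and $Uf=g-i\la f$,
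\[
\langle H^{2k+1}g,f\rangle-\langle f,H^{2k+1}g\rangle=\langle q(H)g,f\rangle-i\la\langle q(H)f,f\rangle .
\]
Hence $|\la|\,|\langle q(H)f,f\rangle|\le C[g]_{2k+1}\|f\|$. For $k=0$ we have $q=2$, and this is \eqref{7a}. In general $(-1)^k\,\Re q(it)\ge t^{2k}-C$ for real $t$. By the spectral theorem,
\[
\|H^kf\|^2\le|\langle q(H)f,f\rangle|+C\|f\|^2\le C\la^{-2}[g]_{2k+1}^2 ,
\]
which proves \eqref{7a}.

For $P\in\U$ we have $(U+i\la)Pf=Pg+[U,P]f$. We apply \eqref{7a} to $Pf$ and use induction on the least $r$ with $(\ad U)^rP=0$, for all $k$ simultaneously. This gives $[Pf]_k\le C(1+|\la|^{-1})^r\|g\|_{s'}$, with $C$ and $s'$ depending on $P$ and $k$.
\qed

For $\la=0$, we use the Casimir operator, which commutes with $U$, to trade $U$ for the hyperbolic element $H$. Let $\U_\fs\subset\U$ be the enveloping algebra of $\fs$, and let $|\cdot|_k$ be the Sobolev norms formed with derivatives along $\fs$ only.

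\begin{lemma}\label{7B}
\begin{enumerate}
\item[(i)] For every $P\in\U_\fs\fs$ there are $C$ and $k$ such that $\|Pf\|\le C|Uf|_k$.
\item[(ii)] For all $k$ and $r\ge1$ there are $C$ and $k'$ such that $|Uf|_k\le C|U^rf|_{k'}$.
\end{enumerate}
\end{lemma}

\pf (i) The element
\[
\Omega=H^2+2(UV+VU)+1=(H+1)^2+4VU
\]
is symmetric and central in $\U_\fs$. Since $V^jH=(H+2j)V^j$, we have
\begin{equation}\label{7b}
\big((H+2j+1)^2-\Omega\big)V^j=-4V^{j+1}U,\qquad j\ge0 .
\end{equation}
For real $a$, the operator $H^2+a^2-\Omega$ is symmetric and commutes with $H$. Therefore
\[
\Re\big\langle((H+a)^2-\Omega)h,Hh\big\rangle=2a\|Hh\|^2 .
\]
Take $a=2j+1$ and $h=H^{b-1}V^jf$, and use \eqref{7b}. We obtain
\begin{equation}\label{7c}
\|H^bV^jf\|\le2\,\|H^{b-1}V^{j+1}Uf\|,\qquad b\ge1,\ j\ge0 .
\end{equation}

Next, put $\alpha_j=\|V^jf\|$ and $\beta_j=\|HV^jf\|$. The symmetric part of $HV^{2j}$ is $-2jV^{2j}$. Hence, for integers $0\le a\le2j$,
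\[
\Re\langle V^aHV^{2j-a}f,f\rangle=2(a-j)(-1)^j\alpha_j^2 ,
\]
and so $2|a-j|\,\alpha_j^2\le\beta_{2j-a}\alpha_a$. For $j\ge1$ this gives $\alpha_j^2\le\beta_{j-1}\alpha_{j+1}$ and $\alpha_{j+1}^2\le\beta_{j+2}\alpha_j$. Consequently,
\begin{equation}\label{7d}
\alpha_j^3\le\beta_{j-1}^2\beta_{j+2},\qquad j\ge1 .
\end{equation}

The space $\U_\fs\fs$ is spanned by the monomials $H^bV^jU^c\ne1$. For $c\ge1$ the assertion is trivial, and for $c=0$ it follows from \eqref{7c} and \eqref{7d}.

\smallskip
(ii) By iteration, it suffices to treat $r=2$. Part (i), applied to $Uf$, bounds $\|PUf\|$ in terms of $U^2f$ for every $P\in\U_\fs\fs$. It remains to bound $\|Uf\|$. From $2U=HU-UH$ and \eqref{7c} we get
\[
2\|Uf\|^2=\Re\langle Hf,U^2f\rangle\le2\,\|VUf\|\,\|U^2f\| ,
\]
and $\|VUf\|$ has just been bounded.
\qed

\begin{proposition}\label{7C}
Let $\fa_H$ be the ideal associated with $H$. Then $U\in\fa_H$, and
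\[
\|\nabla_{\fa_H}f\|_s\le C\|Uf\|_{s'},\qquad f\in C^\infty(M).
\]
\end{proposition}

\pf The first assertion follows from $[H,U]=2U$. Let $Q\in\U$, and choose $r\ge1$ with $(\ad U)^rQ=0$. Then $U^rQ\in\U U$. Lemma \ref{7B}, applied to $Qf$, therefore shows that
\begin{equation}\label{7e}
YQ\prec U\qquad\text{for all } Y\in\fs,\ Q\in\U .
\end{equation}
Now let $[H,P]=\mu P$ with $\mu\ne0$, and put $Q=P^*P$. Then $[H,Q]=2\mu Q$. Using also $H=UV-VU$, we find
\[
\mu\|Pf\|^2=-\Re\langle Hf,Qf\rangle=\Re\langle Vf,UQf\rangle-\Re\langle Uf,VQf\rangle .
\]
By \eqref{7e}, all four functions on the right are bounded in terms of $Uf$. Hence $P\prec U$. Since $\ad H$ is diagonalizable over $\RR$, Lemma \ref{3A}, with $H$ in place of $X$ and with $Z=U$, gives the assertion.
\qed

\noindent{\bf Proof of Theorem \ref{2D}.} In case (i) we have $\fa\ne0$, so $M_\fa$ is a point. The assertion follows from Proposition \ref{2B} and Theorem \ref{2A}.

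In case (ii), let $X=X_h+X_e+U$ be the real Jordan decomposition into commuting hyperbolic, elliptic and nilpotent elements. If $U\ne0$, the Jacobson--Morozov theorem provides $H$ and $V$ as in \eqref{2c}. If $U=0$, we take $H=V=0$. Put $X'=X_e+U$.

The image of $X_h$ in the semisimple algebra $\g/\fa$ is central, so $X_h\in\fa$. Proposition \ref{6A} thus gives
\begin{equation}\label{7f}
\|X'f\|_s\le C\|Xf\|_{s'} .
\end{equation}

Since $G$ has finite center, the closure $T$ of $\exp\RR X_e$ is a compact torus $\RR^l/2\pi\ZZ^l$, and the weights of $T$ in $\g^\CC$ generate a subgroup of finite index in $\ZZ^l$. Let $\omega\in\RR^l$ correspond to $X_e$. The entries of $\omega$ and of $\theta(X)$ have the same $\QQ$-span, and those of $\omega$ are rationally independent. So $|n\cdot\omega|\ge c|n|^{-\tau}$ for all $n\ne0$.

Let $f=\sum_nf_n$ be the Fourier expansion with respect to $T$. This torus commutes with $X$ and $U$, and $(X'f)_n=(U+i\,n\cdot\omega)f_n$. For $n\ne0$, Lemma \ref{7A} and integration by parts on $T$ give
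\[
\|f_n\|_s\le C|n|^{r\tau}\|(X'f)_n\|_{s'}\le C|n|^{-l-1}\|X'f\|_{s''} .
\]
Summing over $n\ne0$ and using \eqref{7f}, we obtain
\begin{equation}\label{7g}
\|f-f_0\|_s\le C\|Xf\|_{s'} .
\end{equation}

For the remaining term we have $Xf_0=(Xf)_0$ and $Uf_0=(X'f)_0$. Put $\fb=\fa+\fa_H$. Propositions \ref{6A} and \ref{7C}, together with \eqref{7f}, show that $\|\nabla_\fb f_0\|_s\le C\|Xf\|_{s'}$. By Proposition \ref{2B}, Theorem \ref{5A} and \eqref{7g}, the function $h=\Pi_\fb f_0$ therefore satisfies
\[
\|f-h\|_s\le C\|Xf\|_{s'} .
\]
It is annihilated by $X_h$ and $U$, which lie in $\fb$. It is also annihilated by $X_e$, because $X_ef_0=0$ and $X_e$ commutes with $\Pi_\fb$. Thus $Xh=0$, and \eqref{2a} holds.
\qed

\noindent{\bf Proof of Theorem \ref{2E}.} If the spectrum of $\ad X$ is not purely imaginary, or if $\theta(X)$ is Diophantine, then $X$ is stable by Theorem \ref{2D}. In the remaining case $X$ is not stable, by Proposition \ref{4B}.
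\qed

\end{document}
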